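\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\partial}\newcommand{\lesa}{\lesssim}\newcommand{\mc}{\mathcal}
\newcommand{\lr}[1]{\langle #1\rangle}\newcommand{\ind}{\mathbf{1}}
\newcommand{\ol}{\overline}\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Large Data for the Damped DKG-System]{Large Data Global Well-Posedness in
the Charge Class for the Dirac-Klein-Gordon System with Critical Damping}
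\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirac-Klein-Gordon system in dimension three is considered with an arbitrarily
small, scale-invariant damping of the scalar field. This system is still charge
critical, and its energy is still unbounded from below. Global well-posedness is
proved for all data in the critical Sobolev space and all masses, and scattering
is proved in the massless case. No smallness, symmetry, angular regularity or a
priori bound is assumed. The proof rests on a Liouville theorem for non-radiating
solutions. The undamped large data problem remains open.
\end{abstract}

\maketitle

\section{Introduction}

The Dirac-Klein-Gordon system is the basic model for the Yukawa interaction of a
spinor with a scalar field. Its energy has no sign, and the only coercive
conserved quantity is the charge $\|\psi(t)\|_{L^2}^2$. In dimensions one and two
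the charge is subcritical, and large solutions exist globally by work of Chadam
\cite{Ch} and Gr\"unrock--Pecher \cite{GP}. In dimension three the charge is
invariant under scaling, and the central question is whether it can concentrate
in finite time.

Let us recall what is known in dimension three. D'Ancona--Foschi--Selberg
\cite{DFS} found the full null structure and proved local well-posedness above the
critical regularity. Small solutions of the massive system scatter, by
Bejenaru--Herr \cite{BH} in subcritical spaces for non-resonant masses, and by
Candy--Herr \cite{CH1} in the critical space with some angular regularity. Large
global solutions are known in special classes, such as the solitary waves of
\cite{EGS} and the solutions with $\ol\psi\psi$ close to zero of \cite{CG,Ba,CH3}.
For general large data there is the conditional result \cite{CH2}, which assumes
that the critical Sobolev norm and a space-time norm stay bounded. See \cite{Bo}
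for a recent account, \cite{Te,Ya} for small data results on the related Hartree
equation, and \cite{CHN} for a class of large solutions of the cubic Dirac
equation.

In this paper we answer the question when the scalar field is subject to an
arbitrarily small damping which respects the scaling. For $\nu>0$ and $M,m\geq0$
we consider
\begin{equation}\label{eq:dkg}
\begin{split}
-i\gamma^\mu\p_\mu\psi+M\psi&=\phi\psi,\\
\Box\phi+m^2\phi+\nu\Lambda\p_t\phi&=\ol\psi\psi,
\qquad \Lambda=(m^2-\Delta)^{\frac12}.
\end{split}
\end{equation}
Here $\psi$ takes values in $\CC^4$, $\phi$ is real, $\Box=\p_t^2-\Delta$,
$\gamma^\mu$ are the Dirac matrices, and $\ol\psi=\psi^\dagger\gamma^0$. We
prescribe
\begin{equation}\label{eq:data}
\psi(0)=\psi_0\in L^2(\RR^3),\qquad
(\phi,\p_t\phi)(0)=(\phi_0,\phi_1)\in\mc H:=\Lambda^{-\frac12}L^2\times\Lambda^{\frac12}L^2 .
\end{equation}
Writing $z=(t,x)$, the rescaling
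\begin{equation}\label{eq:scale}
(\psi,\phi)\mapsto\big(\lambda^{-\frac32}\psi(z_0+z/\lambda),\
\lambda^{-1}\phi(z_0+z/\lambda)\big)
\end{equation}
divides the masses by $\lambda$, and changes neither $\nu$ nor the charge. Thus
\eqref{eq:data} is the critical space, as it is for $\nu=0$. Our main result is as
follows.

\begin{theorem}\label{thm:main}
Let $\nu>0$ and $M,m\geq0$. The problem \eqref{eq:dkg}--\eqref{eq:data} is
globally well-posed on $[0,\infty)$, for data of any size. If the data also belong
to $H^\infty$, the solution is smooth. If $M=m=0$, then $\psi$ scatters in $L^2$
to a free solution, $\nabla_{t,x}\phi\in L^2([0,\infty)\times\RR^3)$, and
$\|\phi(t)\|_{\dot H^{1/2}}\to0$ as $t\to\infty$.
\end{theorem}

Well-posedness means existence in $C([0,\infty),L^2\times\mc H)$, uniqueness among
solutions with $\psi$ locally in the space $X$ of Section \ref{sec:tri}, and
locally Lipschitz dependence on the data. The solitary waves of \cite{EGS} have
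$\p_t\phi=0$ and therefore solve \eqref{eq:dkg} for every $\nu$, so scattering
fails for positive masses.

The damping gives no a priori control of a subcritical norm. With
$H=-i\gamma^0\gamma^j\p_j$, the energy
\[
E=\int\psi^\dagger H\psi+(M-\phi)\ol\psi\psi
+\tfrac12|\p_t\phi|^2+\tfrac12|\Lambda\phi|^2\,dx
\]
satisfies $E'=-\nu\|\Lambda^{1/2}\p_t\phi\|_{L^2}^2$, but at fixed charge it is
unbounded from below. The spinor could therefore pay for any amount of dissipation
by moving to ever higher frequencies of negative energy, and this is what we have
to exclude.

The starting point is that the charge flux through light cones is bounded. This
places $\phi$ in a scale-invariant class of potentials for which free waves have
local energy decay. It also implies that every blow-up limit is
\emph{non-radiating}, so that no minimal counterexample is needed. We then show
that such limits vanish. If the limit concentrates only at bounded frequencies, it
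is regular enough for the energy balance to hold, which forces $\phi$ to be
stationary. Stationary fields are ruled out by spectral theory and a Pohozaev
identity. Otherwise the limit concentrates at the self-similar rate. It is then
supported in a light cone and vanishes by unique continuation.

The division into compactness and rigidity follows Kenig--Merle \cite{KM}, and the
two scenarios resemble those of Killip--Tao--Visan \cite{KTV}. Proposition
\ref{prop:long} is modelled on the long time Strichartz estimates of Dodson
\cite{Do}, with a smallness condition in the spirit of Sterbenz--Tataru \cite{ST}.
Lemma \ref{lem:kato} is a smoothing estimate in the sense of Kato \cite{Ka}. The
use of increments in the energy balance comes from the work of
Constantin--E--Titi \cite{CET} and Duchon--Robert \cite{DR} on Onsager's
conjecture, and the Carleman argument in Subsection \ref{sub:ss} is that of
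Alexakis--Shao \cite{AS}. We also rely on a theorem of Koch--Tataru \cite{KT} and
on linear $V^2$ estimates from \cite{HHK,CH1}.

\begin{remark}
Theorem \ref{thm:main} does not settle the case $\nu=0$, and our bounds are not
uniform in $\nu$. The damping is used in two ways. It localises each dyadic piece
of $\phi$ near its source, and it ensures that a field which loses no energy is
stationary.
\end{remark}

The paper is organised as follows. Section \ref{sec:flux} collects the
consequences of charge conservation. In Section \ref{sec:tri} we introduce the
function spaces and prove the trilinear estimate. Section \ref{sec:loc} contains
the local theory, the long time estimate and a compactness lemma. The Liouville
theorems are proved in Section \ref{sec:rig}, and Theorem \ref{thm:main} in
Section \ref{sec:proof}.

\section{The Charge Flux and its Consequences}\label{sec:flux}

\subsection{Notation and Setup}
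Let $\alpha^j=\gamma^0\gamma^j$ and $\beta=\gamma^0$, so that
$H=-i\alpha\cdot\nabla$, $H^2=-\Delta$ and $H\beta=-\beta H$. With $V=\phi-M$ the
Dirac equation becomes
\begin{equation}\label{eq:dirac}
(\p_t+iH)\psi=iV\beta\psi .
\end{equation}
The parameters $\lambda,\mu,N,L$ range over $2^\ZZ$. We write $u_N=P_Nu$, where
$P_N$ is the usual Littlewood-Paley multiplier with symbol supported in
$N/2\leq|\xi|\leq2N$. By $\wt P_N$ we denote any multiplier with symbol $p(\xi/N)$,
$p\in C_0^\infty(\RR^3\setminus\{0\})$. A function \emph{has frequency $N$} if its
spatial Fourier support lies in $N/4\leq|\xi|\leq4N$. We fix an upper bound $Q$ for
the charge. Implicit constants may depend on $\nu$ and $Q$.

Let $k''+\nu k'+k=0$, $k(0)=0$, $k'(0)=1$. Then $k$ and its derivatives are
$O(e^{-cs})$ for $s\geq0$ and some $c>0$. The second equation in \eqref{eq:dkg} is
solved by
\[
\phi=\phi^{\rm lin}+\mc K(\ind_{t\geq0}\ol\psi\psi),\qquad
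\mc K\rho(t)=\int_{-\infty}^t\Lambda^{-1}k\big((t-s)\Lambda\big)\rho(s)\,ds,
\]
where $\phi^{\rm lin}$ is the homogeneous solution. Its Fourier transform decays
like $e^{-ct\Lambda(\xi)}$, so Plancherel and Bernstein give
\begin{equation}\label{eq:lin}
\|\nabla_{t,x}\phi^{\rm lin}\|_{L^2_{t,x}}+\|\phi^{\rm lin}\|_{L^\infty_tL^3_x}
+\|t\phi^{\rm lin}\|_{L^\infty_{t,x}}\lesa\|(\phi_0,\phi_1)\|_{\mc H},
\qquad \lim_{t\to\infty}t\|\phi^{\rm lin}(t)\|_{L^\infty}=0.
\end{equation}

\subsection{The Flux Bound}
Given $z_0=(t_0,x_0)$, let $\omega=\frac{x-x_0}{|x-x_0|}$ and
$E_\pm=\frac12(1\pm\alpha\cdot\omega)$. These are orthogonal projections with
$\beta E_\pm=E_\mp\beta$, hence
\begin{equation}\label{eq:null}
|\ol vu|\leq|E_+v||E_-u|+|E_-v||E_+u|.
\end{equation}

\begin{definition}
A weakly continuous function $\psi:I\to L^2$ has \emph{bounded flux} if
$\|\psi(t)\|_{L^2}^2\leq Q$ and, for both signs, all $z_0\in\RR^{1+3}$ and all
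$r>0$,
\[
\int_{\{t\in I,\ ||x-x_0|\mp(t-t_0)|\leq r\}}|E_\mp\psi|^2\,dz\leq Qr .
\]
\end{definition}

Sufficiently regular solutions of \eqref{eq:dirac} with real $V$ satisfy
\begin{equation}\label{eq:cons}
\p_t|\psi|^2+\operatorname{div}(\psi^\dagger\alpha\psi)=0 .
\end{equation}
Consequently
$\frac{d}{dt}\int g(t-t_0\mp|x-x_0|)|\psi|^2dx=2\int g'|E_\mp\psi|^2dx$, and the
choice $g'=\ind_{[-r,r]}$ shows that they have bounded flux.

\subsection{A Class of Potentials}
Define the conic shells
\[
\Gamma_\mu(z_0,R)=\big\{|t-t_0|\leq R/\mu,\ \big||t-t_0|-|x-x_0|\big|\leq1/\mu\big\}.
\]
For a function $W$ on $\RR^{1+3}$ let $W^*(t,x)=\sup_{|y-x|\leq1/\mu}|W(t,y)|$ and
\[
[W]_\mu=\sup_{z_0,\ R\geq1}R^{-\frac23}\Big(\mu^2\int_{|x-x_0|\leq R/\mu}W^*(t_0,x)\,dx
+\mu^3\int_{\Gamma_\mu(z_0,R)}W^*\,dz\Big).
\]
This norm is translation invariant, and $\|W\|_{L^\infty}\lesa\mu[W]_\mu$. For
$N\leq\mu$, the shell $\Gamma_N(z_0,R)$ is covered by $O(\mu/N)$ time translates of
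$\Gamma_\mu(z_0,3R\mu/N)$. Hence, with $\kappa_N=N^3\lr{Nx}^{-20}$,
\begin{equation}\label{eq:coarse}
\big[\,|W|*_x\kappa_N\big]_N\lesa(N/\mu)^{\frac43}[W]_\mu,\qquad N\leq\mu .
\end{equation}

If $\psi$ has bounded flux on $I$, we set $\rho=\ind_I\ol\psi\psi$ and, for
$\mu\geq m$,
\[
\phi_\mu=P_\mu\mc K\rho,\qquad W_\mu=|\phi_\mu|+\mu^{-1}|\p_t\phi_\mu|,\qquad
\phi^\sharp=\sum_{\mu\geq m}\phi_\mu .
\]
If $m>0$, the remaining low frequency part of $\mc K\rho$ is bounded by $Cm$.

\begin{lemma}\label{lem:weight}
Suppose that $\psi$ has bounded flux. Then
\begin{equation}\label{eq:ptw}
W_\mu^*(z)\lesa\mu^2\int\lr{\mu(z-z')}^{-20}|\rho(z')|\,dz' .
\end{equation}
Moreover $\|W_\mu(t)\|_{L^p}\lesa\mu^{1-\frac3p}$ for $1\leq p\leq\infty$,
$|\nabla^2_{t,x}\phi_\mu|\lesa\mu^3$, and $[W_\mu]_\mu\lesa1$. If
$0\leq W\leq\min\{W_\mu,\epsilon\mu\}$, then $[W]_\mu\lesa\epsilon^{1/15}$.
\end{lemma}

\begin{proof}
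Since $\mu\geq m$, integration by parts shows that the kernel of
$P_\mu\Lambda^{-1}k(t\Lambda)$ is $O(\mu^2\lr{\mu z}^{-20})$ for $t\geq0$, and that
each derivative costs a factor $\mu$. This gives \eqref{eq:ptw}. The $L^p$ bounds
and the bound on the second derivatives follow from $\|\rho(t)\|_{L^1}\leq Q$ and
the equation for $\phi_\mu$. On either half of a shell, we estimate one factor in
\eqref{eq:null} by the flux and the other by the charge, and obtain
\[
\int_{\Gamma_\mu(z_0,R)}|\rho|\,dz\lesa(1/\mu)^{\frac12}(R/\mu)^{\frac12}.
\]
By \eqref{eq:ptw}, the bracket in the definition of $[W_\mu]_\mu$ is therefore
$O(R^{1/2})$. For $W$ it is also $O(\epsilon R^3)$, and
$(\epsilon R^3)^{1/15}(R^{1/2})^{14/15}=\epsilon^{1/15}R^{2/3}$.
\end{proof}

Summing the $L^2$ and $L^\infty$ bounds, we see that $V=\phi^\sharp$ satisfies
\begin{equation}\label{eq:weak3}
\|V(t)\|_{L^2(A)}\lesa|A|^{\frac16}\quad\text{for }A\subset\RR^3,\qquad
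\|P_N(V(t)f)\|_{L^2}\lesa N\|f\|_{L^2}.
\end{equation}
The same is true of $\mc K\rho$ and of any $V\in L^\infty_tL^3_x$.

\subsection{Testing Against Free Waves}
The next lemma is a version of Cook's method.

\begin{lemma}\label{lem:cook}
Let $\psi$ have bounded flux and solve \eqref{eq:dirac}, where $V+M$ satisfies
\eqref{eq:weak3}. Let $\chi=e^{-itH}\chi_0$ with
$\widehat\chi_0\in C_0^\infty(\RR^3\setminus\{0\})$. Then, for $J=[a,b]$,
\[
\big|\lr{\psi(b),\chi(b)}-\lr{\psi(a),\chi(a)}\big|
\lesa_\chi\min\big\{|J|,\dist(0,J)^{-\frac16}\big\}+M|J| .
\]
\end{lemma}

\begin{proof}
The left-hand side equals $|\int_J\int V\ol\chi\psi|$. The contribution of the mass
and the bound by $|J|$ are clear. So let $M=0$, and consider $t\sim R\geq1$,
negative times being symmetric. Both $\chi$ and $(t-\alpha\cdot x)\chi$ solve the
wave equation, and hence are $O(R^{-1}\lr{t-|x|}^{-11})$. With $z_0=0$ it follows
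that $|E_-\chi|\lesa R^{-2}\lr{t-|x|}^{-10}$. By \eqref{eq:weak3}, the $L^2_{t,x}$
norm of $\lr{t-|x|}^{-5}V$ on $t\sim R$ is $O(R^{5/6})$. Now \eqref{eq:null} and
the flux bound give
\[
\int_{t\sim R}|V||\ol\chi\psi|\,dz
\lesa R^{\frac56}\big(R^{-1}+R^{-2}R^{\frac12}\big)\lesa R^{-\frac16},
\]
and we sum over dyadic $R$.
\end{proof}

\section{Linear and Trilinear Estimates}\label{sec:tri}

\subsection{Local Energy Decay}

\begin{lemma}\label{lem:kato}
Let $\mu,\mu'\leq N$, and let $W,W'\geq0$ satisfy $[W]_\mu,[W']_{\mu'}\leq1$. For
any function $|\theta(t,s)|\leq1$ we have
\[
\Big\|W^{\frac12}\int\theta(t,s)e^{-i(t-s)H}\wt P_N\big(W'^{\frac12}g\big)(s)\,ds\Big\|_{L^2_{t,x}}
\lesa\Big(\frac N\mu\Big)^{\frac13}\Big(\frac N{\mu'}\Big)^{\frac13}\|g\|_{L^2_{t,x}} .
\]
In particular,
$\|W^{1/2}e^{-itH}\wt P_Nf\|_{L^2_{t,x}}\lesa(N/\mu)^{1/3}\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
The second claim follows from the first by $TT^*$. By duality we may assume that
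$\mu'\leq\mu$. We split the integral at $|t-s|=\tau_0:=N/(\mu\mu')$.

The kernel $G$ of $e^{-itH}\wt P_N$ obeys the standard bound
$|G(t,x)|\lesa N^2|t|^{-1}\lr{N(|t|-|x|)}^{-20}$. A shell of width $1/N$ occupies
a fraction $O(\mu/N)$ of each spatial cube of diameter $1/\mu$. Thus, for
$\tau\geq\tau_0$,
\[
\sup_{z'}\int_{|t-t'|\sim\tau}|G(z-z')|W(z)\,dz
\lesa\frac{N^2}\tau\,\frac\mu N\,\mu^{-3}(\mu\tau)^{\frac23}
=N\mu^{-\frac43}\tau^{-\frac13},
\]
and similarly for $W'$. By Schur's test, the region $|t-s|\geq\tau_0$ contributes
$N(\mu\mu')^{-2/3}\tau_0^{-1/3}$, which is the required bound.

In the region $|t-s|\leq\tau_0$ we may drop $\wt P_N$, because it has an integrable
kernel and $[\cdot]_\mu$ is translation invariant. Call the resulting integral $u$,
and partition $\RR^3$ into cubes $B$ of diameter $1/\mu$ and centre $x_B$. By the
strong Huygens principle, $u(t)|_B$ depends only on the values of $g$ in
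$\Gamma_{t,B}=\Gamma_\mu((t,x_B),\mu\tau_0)$. Unitarity and Cauchy-Schwarz give
\[
\|u(t)\|_{L^2(B)}^2\leq\Big(\int\sup_{y:(s,y)\in\Gamma_{t,B}}W'(s,y)\,ds\Big)
\int_{\Gamma_{t,B}}|g|^2\lesa(\mu'\tau_0)^{\frac23}\int_{\Gamma_{t,B}}|g|^2 .
\]
We multiply by $\sup_BW(t)$, sum over $B$ and integrate in $t$. For fixed $z'$,
the condition $z'\in\Gamma_{t,B}$ confines $(t,x_B)$ to
$\Gamma_\mu(z',\mu\tau_0)$. Hence
$\int W|u|^2\lesa(\mu'\tau_0)^{2/3}(\mu\tau_0)^{2/3}\|g\|_{L^2}^2$, as claimed.
\end{proof}

\subsection{Norms and the Energy Inequality}
Let $\|u\|_{V^2}$ be the sum of $\|u\|_{L^\infty_tL^2_x}$ and the $2$-variation of
$t\mapsto e^{itH}u(t)$ in $L^2$. If it is finite, then $e^{itH}u(t)$ has one-sided
limits everywhere, including at $\pm\infty$. Let $S_N$ be a smooth cutoff to
temporal frequencies $|\tau|\leq N/50$, with symbol equal to one near zero, and let
$C_N=e^{-itH}S_Ne^{itH}$. If $u$ has frequency $N$, then
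\begin{align}
N^{\frac12}\|(1-C_N)u\|_{L^2_{t,x}}+N^{-\frac23}\|u\|_{L^3_tL^6_x}
+N^{-\frac13}\|u\|_{L^6_tL^3_x}&\lesa\|u\|_{V^2},\label{eq:str}\\
\sum_q\|P_qu\|_{L^4_{t,x}}^2&\lesa\mu(N/\mu)^{\frac23}\|u\|_{V^2}^2,\label{eq:cube}
\end{align}
where the $P_q$ localise to Fourier cubes of size $\mu\leq N$. The first line
consists of the modulation bound \cite[Corollary 2.18]{HHK} and the wave Strichartz
estimates. The second holds with any exponent larger than $\frac12$ in place of
$\frac23$, see \cite[Lemmas 8.2 and 8.6]{CH1}.

For $u$ of frequency $N$ we define
\begin{gather*}
\|u\|_{K_N}=\sup_{\mu\leq N}\ \sup_{W\geq0,\ [W]_\mu\leq1}
(\mu/N)^{\frac13}\|W^{\frac12}u\|_{L^2_{t,x}},\\
\|u\|_{X_N}=\|u\|_{K_N}+\|u\|_{V^2},\qquad
\|u\|_{Z_N}=\|u\|_{K_N}+N^{\frac12}\|(1-C_N)u\|_{L^2_{t,x}},
\end{gather*}
and for general $u$ we let $\|u\|_X^2=\sum_N\|u_N\|_{X_N}^2$. Norms on an interval
$I$ are the norms of $\ind_Iu$. Multiplication by $\ind_I$ is bounded on $X_N$, all
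these norms are translation invariant, and
\begin{equation}\label{eq:Z}
\|u\|_{Z_N}\lesa\min\big\{\|u\|_{X_N},\ N^{\frac12}\|u\|_{L^2_{t,x}}\big\}.
\end{equation}

\begin{lemma}\label{lem:energy}
Let $t_0\in I$ and $(\p_t+iH)u_N=F_N\in L^1(I,L^2)$. Then
\[
\|u_N\|_{X_N(I)}\lesa\|u_N(t_0)\|_{L^2}+\sup_v\Big|\int_I\lr{F_N,v}\,dt\Big|,
\]
where the supremum is over all $v$ of frequency $N$ with $\|v\|_{X_N}\leq1$.
\end{lemma}

\begin{proof}
Free waves belong to $X_N$ by Lemma \ref{lem:kato}. The $V^2$ norm of the Duhamel
integral is computed by testing $F_N$ against step functions
$v=\sum_j\ind_{I_j}e^{-itH}f_j$ with $\sum_j\|f_j\|_{L^2}^2\leq1$, and these are
bounded in $X_N$ by Lemma \ref{lem:kato}. Its $K_N$ norm is computed by testing
against time cutoffs of
\[
v(t)=(\mu/N)^{\frac13}\int_t^{\pm\infty}e^{-i(t-s)H}\wt P_N(W^{\frac12}g)(s)\,ds,
\qquad\|g\|_{L^2_{t,x}}\leq1 .
\]
The first bound in Lemma \ref{lem:kato} gives $\|v\|_{K_N}\lesa1$. By the dual of
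the second, the increment of $e^{itH}v$ over an interval $J$ is
$O(\|g\|_{L^2(J\times\RR^3)})$, so $\|v\|_{V^2}\lesa1$.
\end{proof}

\subsection{The Trilinear Estimate}
Let $\|V\|_\mu=[\,|V|+\mu^{-1}|\p_tV|\,]_\mu$. A potential given on a time interval
can be extended to $\RR$ with comparable norm, by multiplying its endpoint values
by $e^{-\mu\dist(t,I)}$. We do so without further comment.

\begin{lemma}\label{lem:tri}
Let $V,u,v$ have frequencies $\mu,N,L$. Let $b=(\mu/N)^{1/6}$ if
$\mu\leq\min\{N,L\}$, and $b=(\min\{N,L\}/\mu)^{2/3}$ otherwise. Then
\[
\Big|\int V\ol vu\,dz\Big|\lesa b\,\|V\|_\mu\|u\|_{Z_N}\|v\|_{Z_L},\qquad
\Big|\int V\ol vu\,dz\Big|\lesa b\,\|\nabla_{t,x}V\|_{L^2_{t,x}}\|u\|_{V^2}\|v\|_{V^2}.
\]
\end{lemma}

\begin{proof}
The integral vanishes unless the two largest frequencies are comparable. By
symmetry, assume that $N\leq L$.

\medskip
{\bf High-Low: $N<\mu$.} Here $L\sim\mu$. Since $|u|^2\lesa\kappa_N*|u|^2$, the
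bound \eqref{eq:coarse} gives
\begin{equation}\label{eq:hl}
\int|V||u|^2\,dz\lesa(N/\mu)^{\frac43}[V]_\mu\|u\|_{K_N}^2,
\end{equation}
and the first estimate follows by Cauchy-Schwarz. For the second we place $u$ in
$L^3_tL^6_x$ and $v$ in $L^6_tL^3_x$.

\medskip
{\bf Low-High: $\mu\leq N$.} Here $L\sim N$. By definition,
\begin{equation}\label{eq:lh}
\int|V||u|^2\,dz\lesa(N/\mu)^{\frac23}[V]_\mu\|u\|_{K_N}^2,\qquad
\|Vu\|_{L^2_{t,x}}\lesa\mu^{\frac12}(N/\mu)^{\frac13}[V]_\mu\|u\|_{K_N}.
\end{equation}
Both bounds remain true with $\mu\|V\|_{L^2_{t,x}}$ and $\|u\|_{V^2}$ in place of
$[V]_\mu$ and $\|u\|_{K_N}$. For the first, dominate $|V|$ by a function with
Fourier support in $|\xi|\leq\mu$ and comparable $L^2$ norm, and apply
\eqref{eq:cube}. For the second, apply Bernstein's inequality to $V$. The following
argument therefore proves both estimates.

Let $\Pi_\pm=\frac12(1\pm H/|\nabla|)$. On functions of frequency $N$, the
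operators $C_N$ and $\Pi_\pm$ are convolutions with kernels bounded in $L^1$. The
terms containing $(1-C_N)u$ or $(1-C_L)v$ contribute
$\mu^{1/2}(N/\mu)^{1/3}N^{-1/2}=b$, by the second bound in \eqref{eq:lh}. Next,
$(1-S_N)V$ is the convolution of $N^{-1}\p_tV$ with a kernel bounded in $L^1_t$, so
it contributes $(\mu/N)(N/\mu)^{2/3}\leq b$.

We may thus replace $V,u,v$ with $S_NV,C_Nu,C_Lv$. By the temporal Fourier
supports, only the pairs $(\Pi_\pm u,\Pi_\pm v)$ with equal signs then interact.
As $\Pi_\pm\beta=\beta\Pi_\mp$, we have for a suitable $\wt P_N$
\[
\int V\,\ol{\Pi_\pm v}\,\Pi_\pm u\,dz
=\int\ol{\Pi_\pm v}\,\big[\Pi_\mp\wt P_N,V\big]\Pi_\pm u\,dz .
\]
The commutator applied to $\Pi_\pm u$ is a superposition, of total mass
$O(N^{-1})$, of products of translates of $\nabla V$ and $\Pi_\pm u$. This
contributes $(\mu/N)(N/\mu)^{2/3}$ once more.
\end{proof}

For $V=\sum_\mu V_\mu$ with $V_\mu$ of frequency $\mu$, we interpret $\int V\ol vu$
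as the sum over $\mu$. Lemma \ref{lem:tri} gives
\begin{equation}\label{eq:tri}
\Big|\int V\ol vu\,dz\Big|\lesa\sup_\mu\|V_\mu\|_\mu
\sum_{N,L}\min\Big\{\frac NL,\frac LN\Big\}^{\frac23}\|u_N\|_{Z_N}\|v_L\|_{Z_L},
\end{equation}
and the same bound with $\|\nabla_{t,x}V\|_{L^2_{t,x}}$ and $V^2$ norms on the
right. In particular,
\begin{equation}\label{eq:bil}
\|\ol vu\|_{\dot H^{-1}(\RR^{1+3})}\lesa\|u\|_X\|v\|_X .
\end{equation}

\section{Local Theory and Long Time Estimates}\label{sec:loc}

\subsection{Local Well-Posedness}

\begin{proposition}\label{prop:lwp}
The problem \eqref{eq:dkg}--\eqref{eq:data} is locally well-posed. The maximal
solution on $[0,T^*)$ has bounded flux with $Q=\|\psi_0\|_{L^2}^2$, and it is
smooth if the data also belong to $H^\infty$. If $\psi\in X([0,T^*))$, then
$T^*=\infty$ and, for $M=m=0$, the scattering statements of Theorem
\ref{thm:main} hold.
\end{proposition}

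\begin{proof}
Since $|\Lambda^2-\tau^2+i\nu\tau\Lambda|\gtrsim\tau^2+\Lambda^2$, the operator
$\mc K$ maps $\dot H^{-1}(\RR^{1+3})$ to $\dot H^1(\RR^{1+3})$. Let $I=[0,T)$, and
consider the ball of radius $\eta$ around $e^{-itH}\psi_0$ in $X(I)$. Each $\psi$
in this ball is the sum of a fixed function in $L^\infty_tL^4_x$ and a function of
$X(I)$ norm at most $2\eta$. By \eqref{eq:bil} and the embedding
$L^{4/3}(\RR^{1+3})\subset\dot H^{-1}$, for small $T$ we have
\[
\|\ind_I\ol\psi\psi\|_{\dot H^{-1}}\lesa\eta^2,\qquad
\|\ind_I\ol\psi u\|_{\dot H^{-1}}\lesa\eta\|u\|_{X(I)} .
\]
By \eqref{eq:lin}, $\phi^{\rm lin}(|t|)-M$ is the sum of a function which is
arbitrarily small in $\dot H^1(\RR^{1+3})$ and a function in
$L^\infty_tW^{1,\infty}_x$. Lemma \ref{lem:energy} and \eqref{eq:tri} now show that
the Duhamel map is a contraction if $\eta$ and then $T$ are small. Lipschitz
dependence follows as usual. Every element of $X$ admits the above splitting, which
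gives uniqueness.

For $g\in L^2$, the functions $k^{(j)}(|t-s|\Lambda)\Lambda^{-1/2}g$, $j=0,1$, of
the variables $(s,x)$ have $\dot H^1(\RR^{1+3})$ norm $O(\|g\|_{L^2})$. By
\eqref{eq:bil}, the $\mc H$ norm of $(\mc K\rho,\p_t\mc K\rho)(t)$, with
$\rho=\ind_I\ol vu$, is therefore $O(\|u\|_{X(I)}\|v\|_{X(I)})$. Approximating $u$
and $v$ by finitely many dyadic pieces shows that it is continuous in $t\in\RR$.

The off-diagonal decay in \eqref{eq:tri} lets us insert the weight $\lr N^{3/5}$ in
the linear equation \eqref{eq:dirac}. So $\psi_0\in H^{3/5}$ implies
$\psi\in C_tH^{3/5}$. In that case $\psi,\phi\in C_tL^3$, and \eqref{eq:cons}
follows by mollification. The flux bound for general data follows by
approximation. Suppose next that the data are in $H^\infty$, and that
$\psi\in L^\infty_tH^s$ on a bounded interval, with $s\geq\frac35$. The Sobolev
product law and the gain of almost two derivatives in $\mc K$ give
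$\phi\in L^\infty_tH^{s+1}$. Since $H^{s+1}$ is an algebra, \eqref{eq:dirac} gives
$\psi\in L^\infty_tH^{s+1}$, and smoothness follows by induction.

Finally, if $\psi\in X([0,T^*))$, then $e^{itH}\psi(t)$ converges in $L^2$ as
$t\to T^*$. If $T^*$ were finite, $(\phi,\p_t\phi)$ would converge in $\mc H$ as
well, and the solution would extend. Moreover $\nabla_{t,x}\phi\in L^2_{t,x}$ by
\eqref{eq:lin} and \eqref{eq:bil}, and the trace theorem gives
$\|\phi(t)\|_{\dot H^{1/2}}\to0$.
\end{proof}

\subsection{Concentration Points}
Let $\psi$ have bounded flux, and let $\epsilon=\epsilon(\nu,Q)>0$ be a small
constant, which is fixed in this subsection. We call $(z,\mu)$ a
\emph{concentration point} if $W_\mu(z)>\epsilon\mu$. For an interval $I$, let
$n_\mu(I)$ be the number of dyadic intervals of length $1/\mu$ which contain the
time $t\in I$ of a concentration point $(z,\mu)$. The envelope of a sequence
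$(y_N)$ is
\[
\wt y_N=\sup_L\min\{N/L,L/N\}^{\frac35}y_L .
\]
Note that $\|\wt y\|_{\ell^2}\lesa\|y\|_{\ell^2}$.

\begin{proposition}\label{prop:long}
Let $I$ be bounded, $t_0\in I$, $F\in L^1_tL^2_x$, and let
$V'\in\dot H^1(\RR^{1+3})$ have norm at most $\epsilon$. Suppose that
$u\in L^\infty(I,L^2)$ solves $(\p_t+iH)u=i(\phi^\sharp+V')\beta u+F$. Then
$\|u_N\|_{X_N(I)}\lesa\wt y_N$ uniformly in $I$, where
\[
y_N=\|u_N(t_0)\|_{L^2}+\|F_N\|_{L^1_tL^2_x}
+\|u\|_{L^\infty_tL^2_x}\sum_{\mu>\epsilon N}(N/\mu)^{\frac23}n_\mu(I)^{\frac12}.
\]
\end{proposition}

\begin{proof}
Let $x_N=\|u_N\|_{X_N(I)}$. By \eqref{eq:weak3}, the bounded function $e^{itH}u_N$
has total variation $O(\lr N)$, so its $2$-variation is $O(\lr N^{1/2})$. Together
with \eqref{eq:Z} this gives $x_N=O(\lr N^{1/2})$, with a constant depending on
$u$, $F$ and $I$. Thus $\wt x_N<\infty$.

Choose $0\leq\zeta_\mu(t)\leq1$ with $|\zeta_\mu'|\lesa\mu$, equal to one on the
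intervals counted by $n_\mu(I)$ and supported in their triples. By Lemma
\ref{lem:weight} we have on $I$
\[
\|(1-\zeta_\mu)\phi_\mu\|_\mu\lesa\epsilon^{\frac1{15}},\qquad
\|\zeta_\mu\phi_\mu\|_\mu\lesa1,\qquad
\|\zeta_\mu\phi_\mu\|_{L^1_tL^\infty_x}\lesa n_\mu(I).
\]
We apply Lemma \ref{lem:energy}, with a test function $v$ of frequency $N$. Lemma
\ref{lem:tri} handles the potentials $V'$ and $(1-\zeta_\mu)\phi_\mu$. It also
handles $\zeta_\mu\phi_\mu$ for $\mu\leq\epsilon N$, where the factors $b$ sum to
$O(\epsilon^{1/6})$. For $\mu>\epsilon N$ we use \eqref{eq:hl} or \eqref{eq:lh} to
get
\[
\int_I\int|\zeta_\mu\phi_\mu||v||u|
\leq\Big(\int_I\int|\zeta_\mu\phi_\mu||v|^2\Big)^{\frac12}
\Big(\int_I\int|\zeta_\mu\phi_\mu||u|^2\Big)^{\frac12}
\lesa(N/\mu)^{\frac23}n_\mu(I)^{\frac12}\|u\|_{L^\infty_tL^2_x}.
\]
Altogether,
\[
x_N\lesa y_N+\epsilon^{\frac1{15}}\sum_L\min\{N/L,L/N\}^{\frac23}x_L
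\lesa y_N+\epsilon^{\frac1{15}}\wt x_N .
\]
We take envelopes and absorb the last term.
\end{proof}

Suppose that all concentration points have $\mu\leq1$, and let
$\mc N(I)=\sum_\mu\mu\,n_\mu(I)$. Then $\mc N(I)\lesa1+|I|$ and
$n_\mu(I)\leq\mc N(I)/\mu$. So, for $V'=F=0$ and $c_N=\|u_N(t_0)\|_{L^2}$,
\begin{equation}\label{eq:long}
\|u_N\|_{X_N(I)}\lesa\wt c_N+N^{-\frac35}\mc N(I)^{\frac12}\|u\|_{L^\infty_tL^2_x}.
\end{equation}

We also need a version which is local in space.

\begin{lemma}\label{lem:local}
Let $\psi$ have bounded flux, and suppose that it solves \eqref{eq:dirac} on a
bounded interval $I$, with $|V-\phi^\sharp|\leq A$. Let
$\zeta\in W^{1,\infty}(\RR^3)$ and $\mu_1\geq\max\{1,m\}$. Assume that there is no
concentration point with $\mu\geq\mu_1$, $t\in I$ and
$\dist(x,\operatorname{supp}\zeta)\leq1$. Then $\|\zeta\psi\|_{X(I)}$ is bounded in
terms of $\nu,Q,A,\mu_1,|I|$ and $\|\zeta\|_{W^{1,\infty}}$.
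\end{lemma}

\begin{proof}
Let $U$ be the unit neighbourhood of $\operatorname{supp}\zeta$. For $\mu\geq\mu_1$
let $V_\mu=\wt P_\mu(\ind_U\phi_\mu)$, where $\wt P_\mu P_\mu=P_\mu$ and $V_\mu$
has frequency $\mu$. Then $\|V_\mu\|_\mu\lesa\epsilon^{1/15}$ on $I$, and
$\zeta(\phi_\mu-V_\mu)=O(\mu^{-1})$. Hence $u=\zeta\psi$ solves the Dirac equation
with potential $\sum_{\mu\geq\mu_1}V_\mu$, which obeys \eqref{eq:weak3}, and with a
source bounded in $L^\infty_tL^2_x$. The proof of Proposition \ref{prop:long}
applies with all $n_\mu=0$.
\end{proof}

\subsection{Compactness}

\begin{definition}
Let $I$ be $\RR$, $(-\infty,0)$ or $(0,\infty)$. A \emph{limit solution} on $I$ is
a function $\psi$ with bounded flux which solves \eqref{eq:dirac} in the sense of
distributions, with $V=\phi:=\phi^\sharp$ and $m=0$. It is \emph{non-radiating} if
$e^{itH}\psi(t)\rightharpoonup0$ in $L^2$ as $t$ tends to either endpoint of $I$.
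\end{definition}

\begin{lemma}\label{lem:comp}
Let $\psi_n$ have bounded flux on intervals $I_n\to I$, and let $\phi_n^\sharp$ be
formed with masses $m_n\to0$. Suppose that $\psi_n$ solves \eqref{eq:dirac}, where
$V_n-\phi_n^\sharp\to0$ uniformly on $J\times\RR^3$ for compact $J\subset I$.
Suppose also that on each compact subset of $I\times\RR^3$ the frequencies of the
concentration points are bounded uniformly for large $n$. Then there is a limit
solution $\psi$ such that, along a subsequence,
$\psi_n(t)\rightharpoonup\psi(t)$ for all $t\in I$, and
$\phi_{n,\mu}\to\phi_\mu$ in $C^1_{\rm loc}(\RR^{1+3})$ for all $\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq:weak3} the functions $P_N\psi_n$ are equicontinuous in time. So we
may assume that $\psi_n(t)\rightharpoonup\psi(t)$ for all $t$, and the flux bound
passes to the limit. We claim that $\ol{\psi_n}\psi_n\to\ol\psi\psi$ in the sense
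of distributions. Let $\varphi\in C_0^\infty(J\times\RR^3)$, choose
$\zeta\in C_0^\infty(\RR^3)$ equal to one on its support, and let
$u_n=\ind_J\zeta\psi_n$. By Lemma \ref{lem:local}, $u_n$ is bounded in $X$. The
second estimate in Lemma \ref{lem:tri} gives
\[
\Big|\int\varphi\big(\ol{u_n}u_n-\ol{P_{\leq N}u_n}\,P_{\leq N}u_n\big)dz\Big|
\lesa\sum_\mu\min\{1,(\mu/N)^{\frac16}\}\|\nabla_{t,x}P_\mu\varphi\|_{L^2_{t,x}},
\]
which tends to zero as $N\to\infty$. For fixed $N$, the functions $P_{\leq N}u_n$
converge pointwise and boundedly. This proves the claim.

Since $\rho_n$ is bounded in $L^\infty_tL^1_x$, the kernel and derivative bounds
from Lemma \ref{lem:weight} give $\phi_{n,\mu}\to\phi_\mu$ in $C^1_{\rm loc}$. The
sum over small $\mu$ converges in $L^\infty$ and the sum over large $\mu$ in
$L^\infty_tL^2_x$, uniformly in $n$. Thus $V_n\to\phi$ in $L^2_{\rm loc}$, and we
can pass to the limit in \eqref{eq:dirac}.
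\end{proof}

\section{Liouville Theorems}\label{sec:rig}

\subsection{Stationary Fields}
We use the following result of Koch--Tataru \cite[Theorem 3]{KT}.

\begin{theorem}\label{thm:kt}
Let $E\in\RR\setminus\{0\}$, and let $u\in H^1(\RR^3,\CC^4)$ solve
$(\Delta+E^2)u=\mc Vu$ with a matrix potential $\mc V\in L^{3/2}+L^2$. Then $u=0$.
\end{theorem}

The statement in \cite{KT} is for scalar $u$. It is deduced there from a Carleman
inequality for $\Delta+E^2$, \cite[Proposition 4]{KT}, and the potential enters
only through its norm as a multiplication operator on distant annuli and on small
balls. Adding the Carleman inequalities for the four components gives the version
above.

\begin{proposition}\label{prop:static}
Let $\psi$ be a limit solution on $\RR$ whose concentration points all have
$\mu\leq1$. If $\p_t\phi=0$, then $\phi=0$.
\end{proposition}

\begin{proof}
We have $P_\mu\rho=-\Delta\phi_\mu$. So $\rho\in L^1(\RR^3)$ is independent of time
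and $\phi=(4\pi|x|)^{-1}*\rho$. Split $\rho$ into a bounded part and a part which
is small in $L^1$. Hardy's inequality then shows that $\phi$ is $H$-bounded with
relative bound zero. Hence $H_\phi=H-\phi\beta$ is self-adjoint on $H^1$, and
$\psi(t)=e^{-itH_\phi}\psi(0)$ by duality. Let $u_j$ be the projections of
$\psi(0)$ onto the distinct eigenspaces of $H_\phi$. Multiplication by a test
function is $H_\phi$-compact. Averaging $\rho=\ol\psi\psi$ in time and using the
RAGE theorem \cite[Theorem XI.115]{RS}, we conclude that
\begin{equation}\label{eq:rage}
\rho=\sum_j\ol{u_j}u_j,\qquad\sum_j\|u_j\|_{L^2}^2\leq Q .
\end{equation}

Let $H_\phi u=Eu$. We apply \eqref{eq:long} to $e^{-itE}u$ on $[0,T]$. For a unit
cube $B\subset\RR^3$, the weight $W(t,x)=\ind_B(x)$ has $[W]_1\lesa1$. Thus, for
$N\geq1$,
\[
T^{\frac12}N^{-\frac13}\|P_Nu\|_{L^2(B)}
\lesa\big(1+T^{\frac12}N^{-\frac35}\big)\|u\|_{L^2}.
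\]
Letting $T\to\infty$ gives
$\sup_B\|P_Nu\|_{L^2(B)}\lesa N^{-4/15}\|u\|_{L^2}$, uniformly in $E$. Since
$\frac4{15}>\frac14$, Bernstein's inequality yields
$\sup_B\|u\|_{L^{12/5}(B)}\lesa\|u\|_{L^2}$, and so
$\sup_B\|\rho\|_{L^{6/5}(B)}\lesa1$ by \eqref{eq:rage}. Interpolating with
$\rho\in L^1$, we find that the norms $\|\rho\|_{L^{18/17}(B)}$ over a partition
into unit cubes belong to $\ell^{3/2}$. We split the kernels $|x|^{-2}$ and
$|x|^{-1}$ at $|x|=1$ and apply Young's inequality, to obtain
$\nabla\phi\in L^{3/2}+L^2$ and $\phi\in L^3+L^4$. Applying $H$ to the eigenvalue
equation gives
\[
(\Delta+E^2)u=\big(\phi^2+i(\alpha\cdot\nabla\phi)\beta\big)u .
\]
By Theorem \ref{thm:kt}, zero is the only possible eigenvalue.

Therefore $-\Delta\phi=\ol uu$, where $u\in H^1$ and $Hu=\phi\beta u$. In
particular $\nabla\phi\in H^1$ and $\lr{Hu,u}=\|\nabla\phi\|_{L^2}^2$. Let
$Y=\zeta(x/R)x$, where $\zeta\in C_0^\infty$ equals one near the origin, and let
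$A=Y\cdot\nabla+\frac12\operatorname{div}Y$. As $R\to\infty$,
\[
2\Re\lr{Hu,Au}=\lr{[H,A]u,u}\to\|\nabla\phi\|_{L^2}^2,\qquad
2\Re\lr{\phi\beta u,Au}=\int\Delta\phi\;Y\cdot\nabla\phi\,dx\to\tfrac12\|\nabla\phi\|_{L^2}^2 .
\]
The two left-hand sides are equal, so $\phi=0$.
\end{proof}

\subsection{Concentration at Bounded Frequencies}

\begin{proposition}\label{prop:bounded}
Let $\psi$ be a non-radiating limit solution on $\RR$ whose concentration points
all have $\mu\leq1$. Then $\phi=0$.
\end{proposition}

\begin{proof}
For $0<h\leq1$ write $f^h(t)=f(t+h)$ and $\delta_hf=f^h-f$. For $T\geq1$ let
\[
\mc N(T)=\mc N([-T,T]),\qquad
\mc D(T,h)=h^{-2}\int_{-T}^T\big\||\nabla|^{\frac12}\delta_h\phi(t)\big\|_{L^2}^2dt .
\]
We show that each of these quantities controls the other, with a small constant in
one direction.

\medskip
{\bf Step 1: Concentration forces dissipation.} Call a concentration point
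$(z,\mu)$ \emph{$R$-isolated} if there is no concentration point $(z',\mu')$ with
$\mu'>\mu$ and $|z'-z|\leq R/\mu$. We claim that there is $R\geq1$ such that, for
every $R$-isolated $(z_0,\mu)$ and every $h\leq1/R$,
\begin{equation}\label{eq:unif}
\sum_{\mu/R\leq\lambda\leq R\mu}\lambda h^{-2}\int_{|t-t_0|\leq R/\mu}
\|\delta_h\phi_\lambda(t)\|_{L^2}^2dt\geq\frac\mu R .
\end{equation}
Otherwise, take counterexamples with $R_n\to\infty$ and rescale them by
\eqref{eq:scale} to $(z_0,\mu)=(0,1)$. The rescaled steps $\mu_nh_n$ tend to zero.
Lemma \ref{lem:comp} produces a limit solution on $\RR$ with $\p_t\phi=0$, with no
concentration point of frequency $\mu>1$, and with $W_1(0)\geq\epsilon$. This
contradicts Proposition \ref{prop:static}.

Starting from any concentration point $(z,\mu)$ and passing repeatedly to a nearby
one of higher frequency, we reach an $R$-isolated point $(z',\mu')$ with
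$\mu'\geq\mu$ and $|z'-z|\leq2R/\mu$. In this way we assign to each interval $J$
counted by $n_\mu([-T,T])$ the dyadic interval $J'$ of length $1/\mu'$ containing
$t'$. A given $J'$ is assigned to $O(R)$ intervals of each length
$1/\mu\geq1/\mu'$, so these contribute $O(R\mu')$ to $\mc N(T)$. The intervals $J$
within distance $4R/\mu$ of $\pm T$ contribute $O(R)$ in total. For the others we
sum \eqref{eq:unif} over the distinct $J'$. Each pair $(t,\lambda)$ occurs
$O_R(1)$ times, so
\begin{equation}\label{eq:ND}
\mc N(T)\lesa_R1+\mc D(T,h),\qquad h\leq1/R .
\end{equation}

\medskip
{\bf Step 2: The energy balance.} By Lemma \ref{lem:local} with $\zeta=1$, the norm
$\|\psi\|_{X(J)}$ is bounded in terms of $|J|$. Inserting $P_{\leq N}$ and using
\eqref{eq:tri} to let $N\to\infty$, we obtain from \eqref{eq:dirac} that
\begin{equation}\label{eq:khm}
2\Big[\Im\int\psi^\dagger\psi^h\,dx\Big]_{-T'}^{T'}
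=2\int_{-T'}^{T'}\!\int\delta_h\phi\,\Re(\ol\psi\psi^h)
=\int_{-T'}^{T'}\!\int\delta_h\phi\,\big(\rho+\rho^h-\ol{\delta_h\psi}\,\delta_h\psi\big).
\end{equation}
On the other hand, the equation $\rho=\Box\phi+\nu|\nabla|\p_t\phi$ gives, with
norms in $L^2_x$,
\begin{equation}\label{eq:scalar}
\begin{split}
\lr{\delta_h\phi,\rho+\rho^h}={}&\nu\,\p_h\big\||\nabla|^{\frac12}\delta_h\phi\big\|^2
+\delta_h\big(\|\nabla\phi\|^2-\|\p_t\phi\|^2\big)\\
&+\p_t\Big(\lr{\delta_h\phi,\p_t\phi+\p_t\phi^h}
-\frac\nu2\big\||\nabla|^{\frac12}\delta_h\phi\big\|^2\Big).
\end{split}
\end{equation}
We use this identity with $P_{\leq N}$ inserted in each inner product, and remove
the cutoff after integration. This is legitimate because
$\|\nabla_{t,x}\phi\|_{L^2(J\times\RR^3)}\lesa1$ on unit intervals $J$. Indeed, the
sources at times in $J+[-1,0]$ are handled by \eqref{eq:bil}, and the earlier ones
contribute $\sum_\mu\mu^{1/2}e^{-c\mu}$.

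Let $I=[-T-2,T+2]$ and $x_N=\|\psi_N\|_{X_N(I)}$. By duality, \eqref{eq:tri} and
\eqref{eq:Z} give
$\|P_N(\phi\beta\psi)\|_{L^2(I\times\RR^3)}\lesa N^{1/2}\wt x_N$. We write
$\delta_h\psi_N$ as the integral of $-iH\psi_N+iP_N(\phi\beta\psi)$ over $[t,t+h]$
and use \eqref{eq:Z} again. For $T'\leq T+1$ this gives
\[
\|\delta_h\psi_N\|_{Z_N([-T',T'])}\lesa\min\{1,hN\}\,\wt x_N .
\]
As $\|\delta_h\phi_\mu\|_\mu\lesa1$, the cubic term in \eqref{eq:khm} is now
controlled by \eqref{eq:tri}. We insert \eqref{eq:scalar} into \eqref{eq:khm},
integrate in the step size from $0$ to $h$, and average over $T'\in[T,T+1]$. The
result is
\begin{equation}\label{eq:DN}
\mc D(T,h)\lesa h^{-1}\Big(e(T)+\sum_N\min\{1,hN\}^2\,\wt x_N^2\Big),
\end{equation}
where the boundary terms are collected in
\[
e(T)=\int_{T-1\leq|t|\leq T+2}\|\nabla_{t,x}\phi(t)\|_{L^2}^2dt
+\sup_{|t|\geq T,\ 0<h'\leq1}\|\delta_{h'}\psi(t)\|_{L^2}\lesa1 .
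\]

\medskip
{\bf Step 3: Conclusion.} We have $\mc N(I)\leq\mc N(T)+O(1)$. By \eqref{eq:long},
the sum in \eqref{eq:DN} is $O(1+h^{6/5}\mc N(T))$. Together with \eqref{eq:ND}
this yields
\[
\mc N(T)\lesa_Rh^{-1}+h^{\frac15}\mc N(T).
\]
Fixing $h$ small, we find that $\sup_T\mc N(T)<\infty$. Now \eqref{eq:long} shows
that $\psi_N\in V^2(\RR)$ for each $N$. Hence $e^{itH}\psi_N(t)$ converges strongly
as $t\to\pm\infty$, and the limits vanish because $\psi$ is non-radiating. Letting
$t_0\to-\infty$ in \eqref{eq:long}, we obtain
\[
\|\psi_N\|_{X_N(\RR)}\lesa_\psi N^{-\frac35}.
\]

We claim that $e(T)\to0$. By dominated convergence,
$\|\psi(t)\|_{\dot H^{3/8}}\to0$ as $|t|\to\infty$, and so
$\|\rho(t)\|_{L^{4/3}}\to0$. Therefore $\|\nabla_{t,x}\phi_\mu(t)\|_{L^2}$ tends to
zero, and it is $O(\min\{\mu^{1/2},\mu^{-1/4}\})$. Similarly
$\sup_{h'}\|\delta_{h'}\psi_N(t)\|_{L^2}$ tends to zero, and it is
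$O(\min\{N,N^{-3/5}\})$ by \eqref{eq:weak3}. Summation proves the claim.

Letting $T\to\infty$ in \eqref{eq:DN} now gives
$\mc D(\infty,h)\lesa_\psi h^{1/5}$. Letting $h\to0$ we conclude that $\p_t\phi=0$,
and Proposition \ref{prop:static} applies.
\end{proof}

\subsection{Concentration at the Self-Similar Rate}\label{sub:ss}

\begin{proposition}\label{prop:ss}
Let $\psi$ be a non-radiating limit solution on a half-line whose concentration
points all satisfy $\mu|t|\leq C_0$. Then $\psi=0$.
\end{proposition}

\begin{proof}
In this proof constants may also depend on $C_0$.

\medskip
{\bf Step 1: Regularity.} We apply Proposition \ref{prop:long} on the interval
between $t$ and $t_0$, where $|t_0|>|t|$. There $n_\mu\lesa1$, and $n_\mu=0$ for
$\mu>C_0/|t|$. As in the previous proof, we first deduce that
$\|\psi_N(t_0)\|_{L^2}\to0$ as $|t_0|\to\infty$, and then that
\begin{equation}\label{eq:ssreg}
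\|\psi_N(t)\|_{L^2}\lesa_\sigma(N|t|)^{-\sigma},\qquad N|t|\geq1,
\end{equation}
holds with $\sigma=\frac35$. Suppose that \eqref{eq:ssreg} holds for some
$\sigma>\frac12$, and consider first $|t|\sim1$. By the Sobolev product law,
$\rho(t)$ is bounded in $H^r$ for $r<\min\{\sigma,2\sigma-\frac32\}$. Sources at
time distance $\gtrsim1$ contribute only $O(\mu^{1/2}e^{-c\mu})$ to
$\|\nabla_{t,x}\phi_\mu(t)\|_{L^2}$. Hence $\phi(t)$ is bounded in
$L^4\cap L^\infty$, and $\nabla_{t,x}\phi(t)$ and $\phi(t)^2$ are bounded in
$H^{r+1}$. Applying $\p_t-iH$ to \eqref{eq:dirac} gives
\begin{equation}\label{eq:second}
\Box\psi=\mc V\psi,\qquad\mc V=i(\p_t\phi-\alpha\cdot\nabla\phi)\beta-\phi^2,
\end{equation}
and $\mc V\psi$ is bounded in $H^{r'}$ for $-1<r'<\min\{\sigma,3\sigma-2\}$. The
hypotheses are scale invariant. So for all $t$ we have
$\|\phi(t)\|_{L^\infty}\lesa|t|^{-1}$, and
$\|P_N(\mc V\psi)(t)\|_{L^2}\lesa t^{-2}(N|t|)^{-r'}$ when $N|t|\geq1$. In
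particular $\p_t\psi_N\to0$ as $|t|\to\infty$. Integrating \eqref{eq:second} from
infinity gives \eqref{eq:ssreg} with $1+r'$ in place of $\sigma$. By iteration,
\eqref{eq:ssreg} holds for every $\sigma$. Consequently $\psi\in C^2$, and
\begin{equation}\label{eq:ssbd}
|\mc V|\lesa t^{-2},\qquad
|\nabla_x^\ell\p_t^j\psi|\lesa_\ell|t|^{-\frac32-\ell-j}\quad(\ell\geq0,\ j\leq2).
\end{equation}

\medskip
{\bf Step 2: Support.} By \eqref{eq:cons}, the charge in $|x|\geq R$ tends to zero
as $R\to\infty$, uniformly for $0<|t|\leq1$. By \eqref{eq:ptw}, for large $R$ and
$\mu_1$ there is no concentration point with $|x|\geq R+1$, $|t|\leq\frac12$ and
$\mu\geq\mu_1$. Lemma \ref{lem:local} shows that $\psi(t)$ converges strongly in
$L^2(|x|\geq R_1)$ as $t\to0$, where $R_1=R+3$. The limit is zero because $\psi$ is
non-radiating. By \eqref{eq:cons} once more, $\psi$ is supported in
$|x|\leq|t|+R_1$.

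\medskip
{\bf Step 3: Unique continuation.} From now on we use only the support property,
\eqref{eq:ssbd} and $\Box\psi=\mc V\psi$. Reflecting time, we may assume that the
half-line is $t<0$. Fix $t_0<-R_1-2$, and let
\[
f=|x|^2-(t-t_0)^2,\qquad\Omega=\{f>0\}.
\]
On $\Omega\cap\operatorname{supp}\psi$ we have $t<-1$ and $t_0<t+|x|\leq R_1$. We
extend $\psi$ by zero to the rest of $\Omega$. Taylor's formula from the boundary
of the support and \eqref{eq:ssbd} show that $\psi$ and its derivatives up to order
two decay rapidly in $\Omega$. Moreover $1+f\lesa_{t_0}|t|$ on the support, so
$|\Box\psi|\leq C(1+f)^{-2}|\psi|$.

Write $(t-t_0,x)=e^s\theta$ with $f=e^{2s}$. Then
$-f\Box=\p_s^2+2\p_s+\mc L$, where $\mc L$ is a sum, with signs, of squares of the
Lorentz vector fields. These commute with $\p_s$ and preserve the measure
$ds\,d\theta=f^{-2}dz$. For large $a$ let
\[
g(s)=a(2s+\log\cosh s),\qquad w=e^{g+s}\psi=2^{-a}f^{\frac{a+1}2}(1+f)^a\psi .
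\]
Then
\[
\big|\big(\p_s^2-2g'\p_s+(g')^2-g''-1+\mc L\big)w\big|\leq C\sech^2(s)|w|,
\]
with $C$ independent of $a$. We pair the expression on the left with $-\p_sw$ and
take real parts. There are no boundary terms, since $w$ decays rapidly and vanishes
to high order on $\p\Omega$. We have $g'\geq a$ and
$((g')^2-g'')'\geq a^2\sech^2s$ for $a\geq2$. Hence, with norms in
$L^2(ds\,d\theta)$,
\[
2a\|\p_sw\|^2+\tfrac12a^2\|\sech(s)w\|^2\leq C\|\sech(s)w\|\|\p_sw\| .
\]
For large $a$ this forces $w=0$. Thus $\psi(t_0)=0$, and $\psi=0$ by conservation
of charge.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $(\psi,\phi)$ be the maximal solution from Proposition \ref{prop:lwp}. Assume
that either $T^*<\infty$, or $T^*=\infty$ and $M=m=0$. It suffices to show that
$\psi\in X([0,T^*))$. Let $d(t)=T^*-t$ in the first situation and $d(t)=t$ in the
second.

We begin with three observations. First, by \eqref{eq:lin}, $V-\phi^\sharp$ is
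bounded for $t$ away from zero, and it is $o(1/t)$ uniformly in $x$ if $M=m=0$.
Second, $e^{itH}\psi(t)$ has a weak limit $\psi_+$ as $t\to T^*$, by Lemma
\ref{lem:cook}. Third, the frequencies of the concentration points are bounded on
compact subintervals of $[0,T^*)$, by Bernstein's inequality and the continuity of
$(\mc K\rho,\p_t\mc K\rho)$ in $\mc H$.

\medskip
{\bf Case 1: There are concentration points with $t_n\to T^*$ and
$\mu_nd(t_n)\to\infty$.} We use the doubling argument of \cite{PQS}. Fix
$R_n=\mu_nd(t_n)/4$. If there is a concentration point $(z',\mu')$ with
$\mu'>\mu_n$ and $|t'-t_n|\leq R_n/\mu_n$, replace $(z_n,\mu_n)$ with it and
repeat. The frequency at least doubles each time, so the time moves by at most half
of the original $d(t_n)$, and the process stops. We rescale by \eqref{eq:scale}
with $z_0=z_n$ and $\lambda=\mu_n$. Lemma \ref{lem:comp} gives a limit solution
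$\psi_\infty$ on $\RR$ with $W_1(0)\geq\epsilon$, all of whose concentration points
have $\mu\leq1$.

We check that $\psi_\infty$ is non-radiating. Let $\chi$ be as in Lemma
\ref{lem:cook}, and let $\chi_n$ be the free wave whose rescaling is $\chi$. Then
$\chi_n(0)\rightharpoonup0$. Indeed, along subsequences with $\mu_n\to0$ or
$\mu_n\to\infty$ this follows from the Fourier support, and otherwise
$t_n\to\infty$ and it follows from dispersive decay. Apply Lemma \ref{lem:cook} to
the rescaled solutions $\psi_n$. For $t\geq1$, fixed $t_*<T^*$ and large $n$, we
obtain
\begin{align*}
\big|\lr{\psi_n(t),\chi(t)}-\lr{\psi_+,\chi_n(0)}\big|&\lesa t^{-\frac16}+Md(t_*),\\
\big|\lr{\psi_n(-t),\chi(-t)}-\lr{e^{it_*H}\psi(t_*),\chi_n(0)}\big|&\lesa t^{-\frac16}+Md(t_*),
\end{align*}
with constants depending on $\chi$ and the data. Letting $n\to\infty$ and then
$t_*\to T^*$ gives $|\lr{\psi_\infty(\pm t),\chi(\pm t)}|\lesa t^{-1/6}$. So
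$\psi_\infty$ is non-radiating, which contradicts Proposition \ref{prop:bounded}.

\medskip
{\bf Case 2: All concentration points with $t$ close to $T^*$ satisfy
$\mu d(t)\leq C_0$.} Suppose first that $T^*<\infty$. If the frequencies of the
concentration points are bounded, then Lemma \ref{lem:local} with $\zeta=1$ gives
$\psi\in X([0,T^*))$. Otherwise there are concentration points with
$\mu_n\to\infty$, and we rescale with $z_0=(T^*,x_n)$ and $\lambda=\mu_n$.

Suppose next that $T^*=\infty$. If there are no concentration points at large
times, we apply Proposition \ref{prop:long} on bounded subintervals of
$[t_*,\infty)$, with $t_*$ large and $V'(t)=\phi^{\rm lin}(t_*+|t-t_*|)$. This
gives $\psi\in X([0,\infty))$. Otherwise there are concentration points with
$t_n\to\infty$, hence $\mu_n\to0$, and we rescale with $z_0=(0,x_n)$ and
$\lambda=\mu_n$.

In both remaining situations, Lemma \ref{lem:comp} gives a limit solution
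$\psi_\infty$ on a half-line whose concentration points satisfy $\mu|t|\leq C_0$.
It is nonzero, since $W_1(t,0)\geq\epsilon$ for some $|t|\leq C_0$. The weak trace
$\psi_n(0)$ is the rescaling of a fixed $L^2$ function by a factor tending to $0$
or $\infty$, so $\psi_n(0)\rightharpoonup0$. Lemma \ref{lem:cook} therefore gives
$|\lr{\psi_\infty(t),\chi(t)}|\lesa|t|$. At the infinite end of the half-line we
argue as in Case 1. Thus $\psi_\infty$ is non-radiating, which contradicts
Proposition \ref{prop:ss}. Hence $\psi\in X([0,T^*))$, and Theorem \ref{thm:main}
follows from Proposition \ref{prop:lwp}. \qed

\end{document}
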